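\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\bbR}{\mathbb R}
\newcommand{\uD}{\underline{D}}
\newcommand{\uC}{\underline{C}}
\newcommand{\bu}{\bar u}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calI}{\mathcal I}
\newcommand{\calL}{\mathcal L}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\pfstep}[1]{\smallskip \noindent {\it #1.}}

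\begin{document}

\title[Stable failure of decay]{Stable failure of decay for a scalar quasilinear wave equation \\ satisfying the weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large spherically symmetric solutions of $-\rd_t^2u+a^2(u)\Delta u=0$ in three spatial dimensions. Small localized solutions of this equation are global and decay at a rate close to $t^{-1}$. We prove that, for a large class of uniformly hyperbolic $a$, there is an open set of smooth compactly supported radial data whose solutions are global and smooth but do not decay. They converge to a nonzero constant in a ball that expands linearly in time, and their energy grows linearly.

This follows from a nonlinear stability theorem for an explicit family of self-similar solutions, which may have any amplitude. We also show that the tails of large decaying solutions can have exponents arbitrarily close to any number in $(-1,0)$.
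\end{abstract}
\maketitle

\section{Introduction}
Consider the equation
\begin{equation}\label{eq:main}
-\rd_t^2u+a^2(u)\Delta u=0
\end{equation}
in $\bbR^{1+3}$, where $a:\bbR\to(0,\infty)$ is smooth and $a(0)=1$. We prescribe smooth, compactly supported, spherically symmetric data
\begin{equation}\label{eq:data}
(u,\rd_tu)\restriction_{t=1}=(u_0,u_1).
\end{equation}
We write $r=|x|$ and regard radial functions as functions of $r$.

When $a'(0)\neq0$, equation \eqref{eq:main} is the basic scalar example that satisfies the weak null condition but not the null condition. Small solutions are global and decay \cite{Lin92,Ali,Lin08}. Luk, Oh and Yu \cite{LOY} recently determined their late-time tail. For bounded $x$ it is a continuous superposition of the powers $t^{-1+\Lambda}$, where $\Lambda$ runs over the values of a multiple of the radiation field. For small data these values are close to $0$. It is natural to ask what becomes of this picture for large data, where $\Lambda$ may reach $1$, and in particular whether a global smooth solution with compactly supported data has to decay at all.

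Our main result is that \textbf{decay can fail, and the failure is stable}. The solutions we obtain converge to self-similar states, which we describe first. If $u=\bu(\xi)$ with $\xi=r/t$, then \eqref{eq:main} becomes
\[
\big(a^2(\bu)-\xi^2\big)(\xi\bu)''=0 .
\]
Thus $\xi\bu$ may be any piecewise affine function whose corners lie at \emph{sonic points}, where $a(\bu)=\xi$. The outgoing characteristics of such a solution obey $\ud\xi/\ud\ln t=a(\bu)-\xi$. We require the corners to attract them.

\begin{definition}[Admissible profiles]\label{def:profile}
A continuous function $\bu:[0,\infty)\to\bbR$ is an \emph{admissible profile with $n\geq0$ arcs} if there are points $1=\xi_0>\xi_1>\dots>\xi_n>0$ with the following properties.
\begin{enumerate}
\item $\bu=0$ on $[1,\infty)$, and $\bu$ is constant on $[0,\xi_n]$.
\item On $I_j=[\xi_j,\xi_{j-1}]$, $1\le j\le n$, we have $\bu=b_j+k_j/\xi$ with constants $b_j,k_j$.
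\item The restriction to $I_j$ of $h(\xi):=a(\bu(\xi))-\xi$ has exactly three zeros, $\xi_j<\xi_j^*<\xi_{j-1}$. Its derivative is negative at $\xi_j$ and $\xi_{j-1}$, and positive at $\xi_j^*$.
\end{enumerate}
\end{definition}

In the $(u,t/r)$-plane, the arcs are chords of the graph of $1/a$. If $n\geq1$, then $a(\bu(0))=\xi_n<1$, and therefore $\bu(0)\neq0$. Put $k_0=k_{n+1}=0$ and
\[
\gamma_j(W):=-1-\xi_j^{-2}a'(\bu(\xi_j))\,W .
\]
The one-sided derivatives of $h$ at $\xi_j$ are $\gamma_j(k_j)$ and $\gamma_j(k_{j+1})$, and both are negative.

Our data are obtained by smoothing each corner with an outgoing wave and adding a small perturbation. The outgoing waves need not be small.

\begin{definition}[Initial data]\label{def:data}
Let $\bu$ be admissible, let $M\geq1$ and $c_0\in(0,1)$, and let $\de>0$ be small. Put $J_j=[\xi_j-\de,\xi_j+\de]$ for $0\le j\le n$. We denote by $\calD_\de(\bu,M,c_0)$ the set of smooth radial pairs $(u_0,u_1)$, supported in $\{r\le1+\de\}$, for which $w=ru_0$ and $W=ru_1$ satisfy:
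\begin{enumerate}
\item[(D1)] $|u_0-\bu|+|u_1+ru_0'|+|W'+a(u_0)w''|<M\de$ for all $r$;
\item[(D2)] $|W'|+|W-k_j|<M\de$ on $[\xi_j+\de,\xi_{j-1}-\de]$ for $1\le j\le n$, and $|W'|+|W|<M\de$ on $[0,\xi_n-\de]$;
\item[(D3)] $\int_{J_j}|W'|\,\ud r<M$, and $\gamma_j(W)<-c_0$ on $J_j$, for $0\le j\le n$.
\end{enumerate}
\end{definition}

This set is open, in the $C^2\times C^1$ topology, among smooth radial pairs supported in $\{r\le1+\de\}$. For suitable $M$ and $c_0$ it is nonempty for all small $\de$ (Lemma~\ref{lem:data}).

\begin{theorem}[Main theorem]\label{thm:main}
Let $\bu$ be an admissible profile with $n$ arcs, and let $M\geq1$ and $c_0\in(0,1)$. There exist $\theta,\de_0,C>0$ such that the following holds for $\de\in(0,\de_0)$ and $(u_0,u_1)\in\calD_\de(\bu,M,c_0)$.

The solution of \eqref{eq:main}--\eqref{eq:data} is smooth for all $t\geq1$ and satisfies $|\rd u|\le Ct^{-1}$. There is an admissible profile $U$ with $n$ arcs such that $\|U-\bu\|_{L^\infty}\le C\de$ and
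\begin{equation}\label{eq:conv}
|u(t,x)-U(|x|/t)|\le C\de\,t^{-\theta}\qquad\text{for all } t\geq1,\ x\in\bbR^3 .
\end{equation}
If $n=0$, one may take any $\theta\in(0,c_0)$.
\end{theorem}

We add some comments on the statement.

\begin{remark}[Size of the solutions]
No smallness is assumed of $a-1$, of the profile, or of the first derivatives of the data. Since $u(\lambda t,\lambda x)$ is again a solution, the data can be rescaled to have arbitrarily small support and energy. They remain large in scale-invariant norms.
\end{remark}

\begin{remark}[Sharpening of the corners]
The solution is smooth at every time, whereas the limit $U$ is only Lipschitz. The smoothed corners occupy intervals whose width is $O(\de t^{-\theta})$ in the variable $r/t$. In general $U\neq\bu$, so it is the family of profiles that is asymptotically stable.
\end{remark}

Nontrivial profiles exist under a simple condition on $a$.

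\begin{corollary}[Failure of decay]\label{cor:nodecay}
Suppose that $\inf a>0$ and that
\begin{equation}\label{eq:cond}
\frac1{a(v)}-1>\max\{0,\,-a'(0)v\}\qquad\text{for some }v\in\bbR .
\end{equation}
Then there is a nonempty open set of smooth radial data, supported in a fixed ball, with the following property. Each solution is global and smooth, and there is a constant $u_\infty\neq0$ such that, for some $\theta>0$,
\[
\sup_{|x|\le a(u_\infty)t}|u(t,x)-u_\infty|\ls t^{-\theta},\qquad \int_{\bbR^3}|\rd u(t,x)|^2\,\ud x\asymp t .
\]
\end{corollary}

\begin{remark}[Examples]
Condition \eqref{eq:cond} holds whenever $a'(0)\neq0$ and $(1/a)''(0)>0$. It therefore holds for $a^2=1+u+\frac12u^2$, and for every $a$ with $\inf a>0$ that equals $\sqrt{1+u}$ or $1+u$ near $u=0$. If $a'(0)=0$, it says only that $a<1$ somewhere. When $\inf a>0$, condition \eqref{eq:cond} is also necessary for an admissible profile with $n\geq1$ to exist (Lemma~\ref{lem:profile}).
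\end{remark}

The case $n=0$ of Theorem~\ref{thm:main} concerns large outgoing pulses that do decay. For these, the continuous superposition found in \cite{LOY} persists, and its exponents fill the gap between the small-data rate and the non-decaying states.

\begin{corollary}[Slow tails]\label{cor:tail}
Suppose that $a'(0)\neq0$. Let $\phi\in C_c^\infty(-1,1)$ satisfy $\Lambda_0:=\max\,(a'(0)\phi')\in(0,1)$. For small $\de>0$ there are data with $ru_0=\de\phi(\frac{r-1}\de)$ whose solution is global, and a continuous function $\Lambda(\rho)=a'(0)\phi'(\frac{\rho-1}{\de})+O(\de)$, such that for large $t$
\[
-a'(0)\,u(t,0)\asymp\frac1t\int_{1-\de}^{1+\de}\Lambda^2(\rho)\,t^{\Lambda(\rho)}\,\ud\rho .
\]
In particular, $|u(t,0)|=t^{-1+\Lambda_*+o(1)}$, where $\Lambda_*=\max\Lambda=\Lambda_0+O(\de)$.
\end{corollary}

\begin{remark}[What is not proved]
Both the solutions and the perturbations are spherically symmetric. We do not classify the behavior of all large data. In particular, we do not treat profiles with degenerate or repelling corners, or the fans $a(u)=r/t$, which also solve the self-similar equation.
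\end{remark}

\subsection{Related works}

\subsubsection{Small data}
Global existence for \eqref{eq:main} is due to Lindblad \cite{Lin92} in spherical symmetry and to Alinhac \cite{Ali} in general. Lindblad \cite{Lin08} treated $g^{\alpha\beta}(u)\rd^2_{\alpha\beta}u=0$. The weak null condition was formulated by Lindblad and Rodnianski \cite{LR}; see Keir \cite{Keir} for results on systems. Deng and Pusateri \cite{DP} and Yu \cite{Yu1,Yu2} described the solutions near the light cone. The behavior at timelike infinity was obtained by Yu \cite{Yu3} and by Luk, Oh and Yu \cite{LOY}, the work closest to ours. In all of these papers the characteristics separate at a rate $t^{O(\ep)}$, where $\ep$ is the size of the data. In Corollary~\ref{cor:nodecay} they separate linearly, and the wave zone fills a fixed fraction of the light cone.

\subsubsection{Large data}
As noted in \cite{LOY}, little is known about \eqref{eq:main} beyond small data. Speck \cite{Speck} found an open set of data for which hyperbolicity is lost in finite time when $a^2=1+u$ or $(1+u)^2$. Under the classical null condition, Miao, Pei and Yu \cite{MPY} constructed large global solutions of semilinear equations from short pulse data, and those solutions decay. We know of no earlier example of a global smooth solution of \eqref{eq:main} that has compactly supported data and does not decay.

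\subsubsection{Methods}
We decompose the derivatives of $r\rd_tu$ into ingoing and outgoing waves and estimate the outgoing part in $L^1$, an idea that goes back to John \cite{John}. On each arc we need a Lyapunov functional for a linear system whose coefficients are not small. We build it from the conserved energy associated with scaling, together with exponential weights of the kind used for hyperbolic boundary value problems \cite{CAB}. The repelling sonic point $\xi_j^*$ plays the role of the red-shift at a black hole horizon \cite{DR}. The functional degenerates at the attracting corners, where second derivatives are large. There the outgoing wave matters only through its product with the distance to the corner, and that distance decays.

\subsection{Outline of the paper}
In \textbf{Section~\ref{sec:prelim}} we derive the equations and construct profiles and data. In \textbf{Section~\ref{sec:rays}} we set up a bootstrap argument for the ingoing wave and divide spacetime into zones. \textbf{Section~\ref{sec:zones}} improves the bootstrap assumption zone by zone, from the outside in. Theorem~\ref{thm:main} and Corollary~\ref{cor:nodecay} are proved in \textbf{Section~\ref{sec:proof}}, and Corollary~\ref{cor:tail} in \textbf{Section~\ref{sec:tail}}.

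\section{Preliminaries}\label{sec:prelim}

\subsection{Convention}
Constants, including those implicit in $\ls$, $\asymp$ and $O(\cdot)$, may depend on $a$, $\bu$, $M$, $c_0$ and $\theta$. In Sections~\ref{sec:prelim}--\ref{sec:proof} they do not depend on $\de$ or on the parameters $\ep$ and $S$ introduced below. We always take $\de$ sufficiently small, and we abbreviate $a=a(u)$, $a'=a'(u)$.

\subsection{Local existence}
Smooth compactly supported data give a unique local smooth solution, which is radial if the data are; see \cite{Sogge}. By finite speed of propagation, our solutions vanish for $r\geq t+\de$.

The solution can be continued as long as $u$ and $\rd u$ stay bounded. Indeed, the Gagliardo--Nirenberg and Moser inequalities give
\[
\|[\nabla^m,a^2(u)]\Delta u\|_{L^2}\le C_m\|\nabla u\|_{H^m},
\]
where $C_m$ depends only on $m$ and $\|(u,\nabla u)\|_{L^\infty}$. The $H^m$ energy estimates then close by Gronwall's inequality.

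\subsection{The equations in similarity coordinates}
Let
\[
s=\ln t,\qquad \xi=\frac rt,\qquad H=a-\xi,\qquad G=a+\xi,
\]
\[
D=t(\rd_t+a\rd_r)=\rd_s+H\rd_\xi,\qquad \uD=t(\rd_t-a\rd_r)=\rd_s-G\rd_\xi .
\]
We call the integral curves of $D$ \emph{outgoing rays}, and those of $\uD$ \emph{ingoing rays}. Define
\[
W=r\rd_tu,\qquad Y=t\rd_tu+r\rd_ru=\rd_su,\qquad P=a^{-3/2}DW,\qquad Q=-a^{-3/2}\uD W .
\]
Thus $P$ is the amplitude of the ingoing wave and $Q$ that of the outgoing wave. On the axis $r=0$ we have $W=0$ and $P=Q$. Directly from the definitions,
\begin{equation}\label{eq:alg}
u_\xi=\frac Y\xi-\frac W{\xi^2},\qquad W_\xi=\tfrac12a^{1/2}(P+Q).
\end{equation}
With $\gamma:=\rd_\xi H=a'u_\xi-1$, we also have
\begin{equation}\label{eq:H}
DH=\gamma H+a'Y .
\end{equation}

\begin{lemma}\label{lem:eqs}
Let $u$ be a smooth radial solution of \eqref{eq:main}, and put
\[
\alpha=-\frac{a'}{2a}Du=-\frac{a'}{2a}(Y+Hu_\xi),\qquad \beta=-\frac{a'}{2a}\uD u=-\frac{a'}{2a}(Y-Gu_\xi).
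\]
Then
\begin{gather}
\rd_sP-\rd_\xi(GP)=\alpha Q,\qquad \rd_sQ+\rd_\xi(HQ)=\beta P,\label{eq:PQ}\\
D(rY)=t\,a^{1/2}GP,\qquad \uD(rY)=-t\,a^{1/2}HQ,\label{eq:Y}\\
D(r^2\rd_ru)=t\,(a^{1/2}\xi P-W).\label{eq:ur}
\end{gather}
\end{lemma}

\begin{proof}
The function $w=ru$ satisfies $w_{tt}=a^2w_{rr}$. Hence $W=w_t$ satisfies $(a^{-2}W_t)_t=W_{rr}$. Put $p_\pm=W_r\pm a^{-1}W_t$, $L_\pm=\rd_t\pm a\rd_r$ and $\ell=-\frac12\ln a$. Since $a_t/a=-L_+\ell-L_-\ell$ and $a_r=L_-\ell-L_+\ell$, we find
\[
\rd_tp_\pm\mp\rd_r(ap_\pm)=\pm\Big(\frac{a_t}{a^2}W_t-a_rW_r\Big)=(L_\pm\ell)\,p_\mp-(L_\mp\ell)\,p_\pm .
\]
Multiplying by $e^\ell$ removes the last term. As $P=te^\ell p_+$ and $Q=te^\ell p_-$, a change of coordinates gives \eqref{eq:PQ}.

Next, $rY=tW+rw_r-w$. Therefore $\rd_t(rY)=tW_t+rW_r$ and $\rd_r(rY)=tW_r+ra^{-2}W_t$. It follows that $L_+(rY)=tGp_+$ and $L_-(rY)=-tHp_-$, which is \eqref{eq:Y}. Finally, \eqref{eq:ur} follows from $r^2\rd_ru=rY-tW$.
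\end{proof}

\subsection{Construction of profiles and data}

\begin{lemma}\label{lem:profile}
Suppose that $\inf a>0$. An admissible profile with $n\geq1$ exists if and only if \eqref{eq:cond} holds.
\end{lemma}

\begin{proof}
For a sign $\sigma=\pm1$ and $\tau>0$, let $\varphi(\tau)=\tau^{-1}(1/a(\sigma\tau)-1)$. Then $\varphi(0+)=-\sigma a'(0)$, and $\varphi(\tau)\to0$ as $\tau\to\infty$. Condition \eqref{eq:cond} says that $\sup\varphi>\max\{0,\varphi(0+)\}$ for one of the two signs.

For $\mu>0$ consider the arc $\bu=\sigma\tau$ with $\tau=\mu^{-1}(1/\xi-1)$. On this arc,
\begin{equation}\label{eq:hphi}
h=a(\bu)\,\xi\,\tau\,(\mu-\varphi(\tau)).
\end{equation}
If \eqref{eq:cond} holds, Sard's theorem provides a regular value $\mu$ of $\varphi$ with $\max\{0,\varphi(0+)\}<\mu<\sup\varphi$. The equation $\varphi=\mu$ then has at least two roots, all of them simple. The first two define $\xi_1^*$ and $\xi_1$. By \eqref{eq:hphi}, we obtain an admissible profile with one arc.

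Conversely, the outermost arc of any admissible profile has this form. By \eqref{eq:hphi} it satisfies $\varphi(0+)<\mu<\sup\varphi$.
\end{proof}

\begin{lemma}\label{lem:data}
Let $\bu$ be admissible. Let $w$ be a smooth function that equals $r\bu(r)$ outside $\bigcup_jJ_j$ and satisfies $\int|w''|\,\ud r\le K$. Put $u_0=w/r$. Then there is a function $u_1$ such that \emph{(D1)}, \emph{(D2)} and the first condition in \emph{(D3)} hold, with $M$ depending only on $a$, $\bu$ and $K$. Moreover,
\begin{equation}\label{eq:Wlayer}
W=\xi_j\big(\bu(\xi_j)-w'\big)+O_K(\de)\qquad\text{on }J_j .
\end{equation}
In particular, there are $M$ and $c_0$ such that $\calD_\de(\bu,M,c_0)\neq\emptyset$ for all small $\de$.
\end{lemma}

\begin{proof}
Since $w'$ is bounded, $|u_0-\bu|\ls\de$. Hence $|a(u_0)-r|\ls\de$ on the intervals $J_j$, which contain the support of $w''$. Let $W^\flat(r)=\int_r^\infty a(u_0)w''\,\ud\rho$. The function $W^\flat+rw'-w$ vanishes for $r\geq1+\de$ and has derivative $(r-a(u_0))w''$. It is therefore $O(\de)$.

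On $[0,\xi_n-\de]$ we have $rw'-w=0$, so $W^\flat$ is a constant of size $O(\de)$ there. Let $\chi$ be a fixed cutoff that equals $1$ near $0$ and vanishes for $r\geq\xi_n/2$. Put $W=W^\flat-W^\flat(0)\chi$ and $u_1=W/r$. Then $u_1$ is smooth, and
\[
W'+a(u_0)w''=O(\de),\qquad r(u_1+ru_0')=W+rw'-w=O(\de),
\]
where the last expression vanishes near $r=0$. Since $rw'-w=-k_j$ on $[\xi_j+\de,\xi_{j-1}-\de]$, the stated conditions and \eqref{eq:Wlayer} follow.

For the last claim, smooth each corner of $r\bu(r)$ by convolution with an even nonnegative mollifier supported in $[-\de,\de]$. On $J_j$, the slope $w'$ then lies between the two adjacent slopes of $r\bu$. By \eqref{eq:Wlayer}, $W$ is within $O(\de)$ of the interval with endpoints $k_j$ and $k_{j+1}$. The affine function $\gamma_j$ is negative on that interval.
\end{proof}

We record what (D1)--(D3) give at $s=0$. Everywhere,
\begin{equation}\label{eq:init1}
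|u-\bu|+|Y|+|P|\ls\de,\qquad |W|\ls1 .
\end{equation}
Outside the intervals $J_j$ we have $|w''|\ls\de$. Using $r^2u_0'=\int_0^r\rho\, w''\,\ud\rho$, we obtain
\begin{equation}\label{eq:init2}
|Q|\ls\de\ \text{ outside }\textstyle\bigcup_jJ_j,\qquad \displaystyle\int_{J_j}|Q|\,\ud\xi\ls1,\qquad |u_0'|+|u_1|\ls\de\ \text{ on }[0,\xi_n-\de].
\end{equation}

\section{Analysis along the rays}\label{sec:rays}

\subsection{The bootstrap assumption}
Fix $\theta\in(0,c_0)$. If $n\geq1$, we also require $2\theta<c_*$, where $c_*$ is the smallest of the constants provided by Lemma~\ref{lem:weights} for the arcs of $\bu$. Let $\ep\in[\de,\de^{3/4}]$. Throughout Sections~\ref{sec:rays} and~\ref{sec:zones} we assume that the solution is smooth for $0\le s\le S$ and satisfies
\begin{equation}\label{eq:boot}
|P|\le\ep e^{-\theta s},\qquad |u-\bu(\xi)|\le1 .
\end{equation}
In particular, $a$ is bounded above, and bounded below by some $a_{\min}>0$. We work in the region $\xi\le1+\de e^{-s}$, outside of which $u=0$.

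Followed into the past, every outgoing ray reaches either the axis or the initial slice $s=0$. We call that point its \emph{starting point}. Since $G\geq a_{\min}$, an ingoing ray crosses the whole region within an $s$-interval of bounded length.

\begin{lemma}\label{lem:outgoing}
Let $\xi_\flat=\frac14\min\{\xi_n,a_{\min}\}$. Then:
\begin{enumerate}
\item On an outgoing ray that starts at time $s_0$, $W$ differs from its starting value by $O(\ep e^{-\theta s_0})$.
\item For $\xi\le\xi_\flat$, we have $|t\rd_tu|+|u_\xi|\ls\ep e^{-\theta s}$.
\item Everywhere, $|Y|\ls\ep e^{-\theta s}$ and $|u-\bu|\ls\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $DW=a^{3/2}P$.

For (2), let $r\le\xi_\flat t$, and let $(t',r')$ range over the past outgoing ray of $(t,r)$. Then $t'\geq\frac34t$, so $\ud s\asymp\ud r'/t$ on the ray. If the ray starts on the initial slice, at radius $r_0$, then $t\le\frac43$ and $r_0\le\xi_n/3$. By \eqref{eq:init2}, $|W|\ls\de r_0$ and $|r^2\rd_ru|\ls\de r_0^2$ at that point. If the ray starts on the axis, both quantities vanish there.

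In either case, integrating $DW=a^{3/2}P$ gives $|W|\ls\ep t^{-1-\theta}r'$ along the ray. Integrating \eqref{eq:ur} then gives $|r^2\rd_ru|\ls\ep t^{-1-\theta}r^2$. This proves (2), and with it the bound on $Y$ for $\xi\le\xi_\flat$.

For $\xi\geq\xi_\flat$, the first equation in \eqref{eq:Y} gives $|rY|\ls\de+\ep e^{(1-\theta)s}$, which is the claimed bound. Finally, integrate $\rd_su=Y$ at fixed $\xi$.
\end{proof}

\subsection{The zones}
Let $\xi=\xi_j^\pm(s)$ be the outgoing ray that starts from $\xi_j\pm\de$ at $s=0$. Note that $\xi_0^+=1+\de e^{-s}$. These rays divide the region into the \emph{layers}, the \emph{arc zones} and the \emph{interior}:
\[
\calL_j=\{\xi_j^-\le\xi\le\xi_j^+\}\ \ (0\le j\le n),\qquad \calA_j=\{\xi_j^+\le\xi\le\xi_{j-1}^-\}\ \ (1\le j\le n),\qquad \calI=\{\xi\le\xi_n^-\}.
\]
An outgoing ray never changes zone. An ingoing ray meets the zones in the order $\calL_0,\calA_1,\calL_1,\dots,\calL_n,\calI$.

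\begin{lemma}\label{lem:zones}
We have $|\xi_j^\pm-\xi_j|\ls\ep$, and the following hold.
\begin{enumerate}
\item In $\calL_j$: $\gamma\le-\theta$, \ $\xi_j^+-\xi_j^-\le2\de e^{-\theta s}$, and $|H|\ls\ep e^{-\theta s}$.
\item In $\calA_j$: $u_\xi=-k_j/\xi^2+O(\ep)$.
\item In $\calI$: $|u_\xi|\ls\ep$, and hence $\gamma=-1+O(\ep)$.
\end{enumerate}
In particular, $u_\xi$, $\gamma$, $\alpha$ and $\beta$ are $O(1)$ everywhere.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:outgoing}, $\frac{\ud}{\ud s}\xi_j^\pm=h(\xi_j^\pm)+O(\ep)$. Both one-sided derivatives of $h$ at its zero $\xi_j$ are negative. This gives the first claim.

By \eqref{eq:alg} and Lemma~\ref{lem:outgoing}, for $\xi\geq\xi_\flat$ we have
\[
u_\xi=-\xi^{-2}W_{\rm start}+O(\ep),
\]
where $W_{\rm start}$ is the value of $W$ at the starting point of the outgoing ray. Together with (D2) and Lemma~\ref{lem:outgoing}(2), this proves (2) and (3).

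In $\calL_j$, the same formula and (D3) give $\gamma=\gamma_j(W_{\rm start})+O(\ep)\le-c_0+C\ep$. This is less than $-\frac12(c_0+\theta)$. The bound on the width follows from $\frac{\ud}{\ud s}(\xi_j^+-\xi_j^-)=\int_{\xi_j^-}^{\xi_j^+}\gamma\,\ud\xi$. The bound on $H$ follows by integrating \eqref{eq:H}, since $|H|\ls\de$ on $J_j$ at $s=0$.
\end{proof}

\subsection{Transport estimates}
The first equation in \eqref{eq:PQ} reads $\uD P=(\gamma+2)P+\alpha Q$. For a segment $\uC$ of an ingoing ray, running from $p_0$ to $p$, we therefore have
\begin{equation}\label{eq:Pray}
|P(p)|\ls|P(p_0)|+\int_{\uC}|\alpha||Q|\,\ud s .
\end{equation}
The next lemma controls integrals of $Q$. On ingoing rays $|\ud\xi|\asymp\ud s$.

\begin{lemma}\label{lem:mass}
Let $\calZ$ be one of the zones, with time slices $\calZ_s$. Let $g\geq0$ be Lipschitz, with $Dg\le0$ in $\calZ$. Let $\Sigma\subset\calZ\cap\{s_1\le s\le s_2\}$ be a segment of an ingoing ray or of a time slice. Then
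\begin{equation}\label{eq:mass}
\int_\Sigma g|Q|\,|\ud\xi|\ls\int_{\calZ_{s_1}}g|Q|\,\ud\xi+\int_{s_1}^{s_2}\!\!\int_{\calZ_s}g|P|\,\ud\xi\,\ud s+\int_{s_1}^{s_2}g|P|\restriction_{\xi=0}\ud s,
\end{equation}
where the last term is present only if $\calZ=\calI$. In particular,
\begin{equation}\label{eq:mass1}
\int_\Sigma|Q|\,|\ud\xi|\ls1\ \text{ in }\calL_j,\qquad \int_\Sigma|Q|\,|\ud\xi|\ls\ep\ \text{ in }\calA_j\text{ and }\calI .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:PQ}, $\rd_s(g|Q|)+\rd_\xi(Hg|Q|)\le g|\beta||P|$ in the sense of distributions. Integrate this over the part of $\{s\geq s_1\}$ swept out by the past outgoing rays from $\Sigma$. There is no flux through outgoing rays. The flux through an ingoing segment is $(H+G)g|Q|\,\ud s=2ag|Q|\,\ud s$. The inflow at the axis is $ag|P|\,\ud s$. This proves \eqref{eq:mass}.

For \eqref{eq:mass1}, take $g=1$ and $s_1=0$, and use \eqref{eq:init2} and \eqref{eq:boot}.
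\end{proof}

\section{Analysis in the layers, the arc zones and the interior}\label{sec:zones}

In this section we take $\ep=\de^{3/4}$, so that $\ep^3\le\de^2$. For each zone we show that the bound
\begin{equation}\label{eq:good}
|P|\ls\de e^{-\theta s}
\end{equation}
holds throughout the zone once it holds on its outer boundary.

The past ingoing segment $\uC$ of a point in the zone begins either on the outer boundary or on the initial slice. Its $s$-length is bounded. By \eqref{eq:init1} and \eqref{eq:Pray}, it is thus enough to prove
\begin{equation}\label{eq:goal}
\int_{\uC}|\alpha||Q|\,\ud s\ls\de e^{-\theta s}.
\end{equation}

\subsection{The layers}

\begin{proposition}\label{prop:layer}
If \eqref{eq:good} holds on $\{\xi=\xi_j^+\}$, then it holds in $\calL_j$.
\end{proposition}

\begin{proof}
Integrate the first equation in \eqref{eq:Y} along the ray $\xi=\xi_j^+$, and then integrate \eqref{eq:H} along the same ray. This gives $|Y|+|H|\ls\de e^{-\theta s}$ there. The layer has width at most $2\de e^{-\theta s}$ and $\rd_\xi H=O(1)$. Hence $|H|\ls\de e^{-\theta s}$ in all of $\calL_j$.

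Now integrate the second equation in \eqref{eq:Y} along $\uC$. By \eqref{eq:mass1}, we obtain $|Y|\ls\de e^{-\theta s}$ in $\calL_j$. Therefore $|\alpha|\ls|Y|+|H|\ls\de e^{-\theta s}$, and \eqref{eq:goal} follows from \eqref{eq:mass1}.
\end{proof}

\subsection{A Lyapunov functional on an arc}
Fix an arc, and write $[\eta_-,\eta_+]=I_j$ and $\eta_*=\xi_j^*$. For $\eta\in I_j$ put
\[
\bar G=a(\bu(\eta))+\eta,\qquad m=-\frac{a'(\bu)}{2a(\bu)}\,\bu'(\eta),\qquad d=(\eta_+-\eta)(\eta-\eta_-).
\]
On the profile itself, the coefficients $G,H,\alpha,\beta$ in \eqref{eq:PQ} equal $\bar G,h,hm,-\bar Gm$. Note that $h<0$ on $(\eta_-,\eta_*)$ and $h>0$ on $(\eta_*,\eta_+)$.

For general coefficients and for weights $A(\eta)$ and $B(\eta)$, the system \eqref{eq:PQ} gives
\begin{equation}\label{eq:energyid}
\begin{split}
&\rd_s(AP^2+BQ^2)+\rd_\eta(BHQ^2-AGP^2)\\
&\qquad=(A\,\rd_\eta G-A'G)P^2+(B'H-B\,\rd_\eta H)Q^2+2(A\alpha+B\beta)PQ .
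\end{split}
\end{equation}
Let $\calQ_{A,B}(P,Q)$ denote the right-hand side evaluated with the coefficients of the profile.

\begin{lemma}\label{lem:weights}
There are piecewise smooth weights $A$ and $B$ on $I_j$, and a constant $c_*>0$, depending only on $a$ and the arc, with the following properties.
\begin{enumerate}
\item $A\asymp1$, and $A$ is continuous apart from an upward jump at $\eta_*$.
\item $B$ is continuous, $B\asymp d^2$, and $|B'|\ls d$.
\item $\calQ_{A,B}(P,Q)\le-2c_*(AP^2+BQ^2)$ wherever the weights are differentiable.
\end{enumerate}
\end{lemma}

\begin{proof}
\pfstep{Step~1: Weights on $[\eta_*,\eta_+]$}
Let $A_1=g_1\bar G$ and $B_1=g_2h$. In terms of $p=\bar GP$ and $q=hQ$,
\[
\calQ_{A_1,B_1}=-g_1'\,p^2+g_2'\,q^2+2(g_1-g_2)\,m\,pq .
\]
This vanishes when $g_1=g_2=1$, which expresses the conservation law associated with scaling. We take instead
\[
g_1=1+\mu e^{K\eta},\qquad g_2=(1-\mu e^{K\eta})\min\Big\{1,\frac{\eta_+-\eta}{\varrho}\Big\},
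\]
where $K=1+2\max|m|$, $\mu=\frac12e^{-K}$, and $\varrho>0$ is small.

For $\eta<\eta_+-\varrho$, the form equals $-\mu e^{K\eta}(Kp^2+Kq^2-4mpq)$, which is negative definite. For $\eta>\eta_+-\varrho$, we have $g_1'\geq\mu K$, $g_2'\le-\frac1{2\varrho}$ and $|g_1-g_2|\le2$. The form is then negative definite provided that $\mu K>8\varrho\max m^2$.

Fix such a $\varrho$, and extend $A_1$ and $B_1$ by zero to $[\eta_-,\eta_*)$. Then $B_1$ is continuous, because $h(\eta_*)=0$, and it vanishes to second order at $\eta_+$. For some $c>0$,
\begin{equation}\label{eq:Q1}
\calQ_{A_1,B_1}\le-c\,(P^2+h^2Q^2)\,1_{\{\eta>\eta_*\}} .
\end{equation}

\pfstep{Step~2: Weights on $[\eta_-,\eta_*]$}
Let $A_2=e^{N\eta}\bar G$ and $B_2=e^{N\eta}d^2$ on all of $I_j$. Put $\tilde q=d\,Q$ and $\psi=2hd'/d-h'$. Then
\[
e^{-N\eta}\calQ_{A_2,B_2}=-N\bar G^2P^2+(Nh+\psi)\,\tilde q^{\,2}+2\Big(\frac hd-d\Big)\bar Gm\,P\tilde q .
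\]
The functions $h/d$ and $\psi$ are continuous on $I_j$. Moreover,
\[
\psi(\eta_-)=h'(\eta_-)<0,\qquad \psi(\eta_*)=-h'(\eta_*)<0,
\]
and $h<0$ between these two points. Hence $Nh+\psi\le-c'<0$ on $[\eta_-,\eta_*]$ for all large $N$, with $c'$ independent of $N$. For large $N$, the form is therefore negative definite in $(P,\tilde q)$ on $[\eta_-,\eta_*]$. Fix such an $N$. By continuity, the form is negative definite on $[\eta_-,\eta_*+\varrho']$ for some $\varrho'>0$.

\pfstep{Step~3: Combination}
On $[\eta_*+\varrho',\eta_+]$ we have $d\asymp h$, so $|\calQ_{A_2,B_2}|\ls P^2+h^2Q^2$ there. By \eqref{eq:Q1}, the weights $A=A_1+\nu A_2$ and $B=B_1+\nu B_2$ have the required properties when $\nu>0$ is small.
\end{proof}

\subsection{The arc zones}

\begin{proposition}\label{prop:arc}
If \eqref{eq:good} holds on $\{\xi=\xi_{j-1}^-\}$, then it holds in $\calA_j$. Moreover,
\begin{equation}\label{eq:arcL1}
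\int_{(\calA_j)_s}d\,|Q|\,\ud\xi\ls\de e^{-\theta s},
\end{equation}
where $d$ is regarded as a function on $\calA_j$ through \eqref{eq:straighten} below.
\end{proposition}

\begin{proof}
\pfstep{Step~1: Straightening the boundaries}
Parametrize $\calA_j$ by $(s,\eta)$ with $\eta\in I_j$, where
\begin{equation}\label{eq:straighten}
\xi=X(s,\eta):=\xi_j^+(s)+\kappa(s)(\eta-\eta_-),\qquad \kappa=\frac{\xi_{j-1}^--\xi_j^+}{\eta_+-\eta_-}.
\end{equation}
The two boundary rays belong to layers. So Lemma~\ref{lem:zones} gives
\[
|X-\eta|+|\kappa-1|\ls\ep,\qquad |\rd_sX|+|\rd_s\kappa|\ls\ep e^{-\theta s}.
\]
In the new coordinates, $\tilde P=\kappa P$ and $\tilde Q=\kappa Q$ satisfy \eqref{eq:PQ} with the same $\alpha$ and $\beta$, and with the speeds
\[
\tilde G=\kappa^{-1}(G+\rd_sX),\qquad \tilde H=\kappa^{-1}(H-\rd_sX).
\]
By Lemmas~\ref{lem:outgoing} and~\ref{lem:zones},
\begin{equation}\label{eq:coef1}
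|\tilde G-\bar G|+|\rd_\eta\tilde G-\bar G'|+|\rd_\eta\tilde H-h'|+|\beta+\bar Gm|\ls\ep .
\end{equation}
Both $\tilde H$ and $h$ vanish at $\eta_\pm$. Hence \eqref{eq:coef1} implies $|\tilde H-h|\ls\ep d$. Since $H=\kappa\tilde H+\rd_sX$ and $|Y|\ls\ep e^{-\theta s}$, we also obtain
\begin{equation}\label{eq:coef2}
|\alpha-hm|\ls\ep d+\ep e^{-\theta s}.
\end{equation}

\pfstep{Step~2: The energy estimate}
Let $E(s)=\int_{I_j}(A\tilde P^2+B\tilde Q^2)\,\ud\eta$, with the weights from Lemma~\ref{lem:weights}. By \eqref{eq:init1} and \eqref{eq:init2}, $E(0)\ls\de^2$. We integrate \eqref{eq:energyid} for $(\tilde P,\tilde Q)$ over $[\eta_-,\eta_*]$ and over $[\eta_*,\eta_+]$.

Consider first the boundary terms. Those containing $\tilde Q$ vanish at $\eta_\pm$ and cancel at $\eta_*$. Those containing $\tilde P$ contribute nonpositively to $E'$ at $\eta_-$, and also at $\eta_*$ because $A$ jumps upward. The contribution at $\eta_+$ is $O(\de^2e^{-2\theta s})$ by hypothesis.

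Next we use \eqref{eq:coef1}, \eqref{eq:coef2}, the bound $|\tilde H-h|\ls\ep d$, and the bounds $B\ls d^2$ and $|B'|\ls d$. They show that the right-hand side of \eqref{eq:energyid} differs from $\calQ_{A,B}(\tilde P,\tilde Q)$ by
\[
O\big(\ep\,(\tilde P^2+d^2\tilde Q^2)\big)+O\big(\ep e^{-\theta s}|\tilde P||\tilde Q|\big).
\]
The first error is absorbed by Lemma~\ref{lem:weights}(3). The second is not controlled by $E$. However, by \eqref{eq:boot} and \eqref{eq:mass1}, its integral is $O(\ep^3e^{-2\theta s})$. Thus
\[
E'\le-c_*E+C(\de^2+\ep^3)e^{-2\theta s}.
\]
Since $2\theta<c_*$ and $\ep^3\le\de^2$, we conclude that $E\ls\de^2e^{-2\theta s}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:arcL1b}
\int_{(\calA_j)_s}\big(|P|+d\,|Q|\big)\,\ud\xi\ls\de e^{-\theta s}.
\end{equation}
This includes \eqref{eq:arcL1}.

\pfstep{Step~3: The pointwise bound}
We have $|Dd|=|\tilde Hd'|\le Cd$. So Lemma~\ref{lem:mass} applies with $g=e^{-Cs}d$. We use it on the bounded $s$-interval spanned by $\uC$. Together with \eqref{eq:arcL1b}, it gives $\int_{\uC}d\,|Q|\,\ud s\ls\de e^{-\theta s}$.

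By \eqref{eq:coef2}, $|\alpha|\ls d+\ep e^{-\theta s}$. Using \eqref{eq:mass1} for the second term, we find
\[
\int_{\uC}|\alpha||Q|\,\ud s\ls(\de+\ep^2)e^{-\theta s},
\]
which is \eqref{eq:goal}.
\end{proof}

\subsection{The interior}

\begin{proposition}\label{prop:interior}
If \eqref{eq:good} holds on $\{\xi=\xi_n^-\}$, then it holds in $\calI$. Moreover, with $d_{\calI}=\xi_n^-(s)-\xi$,
\begin{equation}\label{eq:intL1}
\int_{\calI_s}d_\calI|Q|\,\ud\xi\ls\ep e^{-\theta s}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:zones}(3),
\[
Dd_\calI=\int_\xi^{\xi_n^-}\gamma\,\ud\xi'\le-(1-C\ep)\,d_\calI .
\]
So $g=e^{\theta's}d_\calI$, with $\theta'=\frac12(1+\theta)$, satisfies $Dg\le0$. Apply Lemma~\ref{lem:mass} with $s_1=0$. The right-hand side of \eqref{eq:mass} is $O(\ep e^{(\theta'-\theta)s_2})$. This proves \eqref{eq:intL1}, as well as the same bound for $\int_{\uC}d_\calI|Q|\,\ud s$.

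In $\calI$ we have $|u_\xi|\ls\ep$ and $|H|\ls d_\calI+\ep e^{-\theta s}$. Hence $|\alpha|\ls\ep e^{-\theta s}+\ep d_\calI$. With \eqref{eq:mass1}, this gives $\int_{\uC}|\alpha||Q|\,\ud s\ls\ep^2e^{-\theta s}$, which implies \eqref{eq:goal}.
\end{proof}

\section{Global existence and convergence (Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:nodecay})}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\pfstep{Step~1: Global existence}
Take $\ep=\de^{3/4}$. By \eqref{eq:init1}, the inequalities \eqref{eq:boot} hold strictly at $s=0$. Suppose that they hold on $[0,S]$.

On the ray $\xi=\xi_0^+$ we have $P=0$. Apply Propositions~\ref{prop:layer}, \ref{prop:arc} and~\ref{prop:interior} in turn to $\calL_0,\calA_1,\dots,\calL_n,\calI$. We obtain $|P|\le C\de e^{-\theta s}$ everywhere. Lemma~\ref{lem:outgoing} gives $|u-\bu|\le C\ep$. For small $\de$, both bounds improve \eqref{eq:boot}.

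By continuity, \eqref{eq:boot} holds for as long as the solution exists. Lemmas~\ref{lem:outgoing} and~\ref{lem:zones} then show that $u$, $u_\xi=t\rd_ru$ and $t\rd_tu=Y-\xi u_\xi$ are bounded. The solution is therefore global, and $|\rd u|\ls t^{-1}$.

\pfstep{Step~2: Convergence}
We now know \eqref{eq:boot} for all $s$ with $\ep=C\de$. So the estimates of Section~\ref{sec:rays} hold with this value of $\ep$. In particular,
\[
|\rd_su|=|Y|\ls\de e^{-\theta s}.
\]
Hence $u$ converges at fixed $\xi$ to a Lipschitz function $U(\xi)$. The function $U$ satisfies \eqref{eq:conv} and $\|U-\bu\|_{L^\infty}\ls\de$, and it vanishes for $\xi\geq1$.

\pfstep{Step~3: The limit is an admissible profile}
By Lemma~\ref{lem:zones}(1), the rays $\xi_j^+$ and $\xi_j^-$ have a common limit $\hat\xi_j=\xi_j+O(\de)$, and $a(U(\hat\xi_j))=\hat\xi_j$. Also $\hat\xi_0=1$.

By \eqref{eq:alg}, \eqref{eq:good}, \eqref{eq:arcL1} and \eqref{eq:intL1}, $W_\xi\to0$ in $L^1_{\rm loc}$ away from the points $\hat\xi_j$. Since $\xi^2u_\xi=\xi Y-W$ and $Y\to0$ uniformly, we have $(\xi^2U')'=0$ away from these points. On $[0,\hat\xi_n]$ this forces $U$ to be constant, because $U$ is bounded. On $[\hat\xi_j,\hat\xi_{j-1}]$ it gives $U=\hat b_j+\hat k_j/\xi$, with $|\hat b_j-b_j|+|\hat k_j-k_j|\ls\de$.

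The function $a(\hat b_j+\hat k_j/\xi)-\xi$ is thus $O(\de)$-close in $C^1$ to $a(b_j+k_j/\xi)-\xi$, on a fixed neighborhood of $I_j$. It therefore has exactly three zeros there, with the required signs of the derivative. The outer two are $\hat\xi_j$ and $\hat\xi_{j-1}$. This shows that $U$ is admissible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nodecay}]
Lemma~\ref{lem:profile} provides an admissible profile with one arc. By Lemma~\ref{lem:data}, we can choose $M$, $c_0$ and $\de<\de_0$ such that the open set $\calD_\de(\bu,M,c_0)$ is nonempty. For data in this set, let $u_\infty=U(0)$. Then $a(u_\infty)=\hat\xi_1<1$, so $u_\infty\neq0$. Moreover, $U=u_\infty$ on $[0,a(u_\infty)]$. The first claim is now \eqref{eq:conv}.

For the second claim, write
\[
\int_{\bbR^3}|\rd u|^2\,\ud x=4\pi t\int_0^{\infty}\big((t\rd_tu)^2+u_\xi^2\big)\,\xi^2\,\ud\xi .
\]
The integrand is bounded and supported in $\xi\le2$. In $\calA_1$ we have $u_\xi=-k_1/\xi^2+O(\de)$, and $k_1\neq0$. Hence the last integral is comparable to $1$.
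\end{proof}

\section{Slow tails (Proof of Corollary~\ref{cor:tail})}\label{sec:tail}

\begin{proof}[Proof of Corollary~\ref{cor:tail}]
Take $\bu=0$, so that $n=0$, and apply Lemma~\ref{lem:data} with $w=\de\phi(\frac{r-1}\de)$. On $J_0$ we have $W=-\phi'(\frac{r-1}{\de})+O(\de)$, and hence $\gamma_0(W)\le-1+\Lambda_0+O(\de)$. So Theorem~\ref{thm:main} applies with
\[
c_0=\tfrac9{10}(1-\Lambda_0),\qquad \theta=\tfrac23(1-\Lambda_0).
\]
Here $U=0$, and the estimates of Section~\ref{sec:rays} hold with $\ep=C\de$. In what follows, the constants in $\asymp$ may depend on the solution.

\pfstep{Step~1: An exact formula}
Let $L_\pm=\rd_t\pm a\rd_r$ and $\Gamma(u)=\int_0^ua^{1/2}(v)\,\ud v$. By \eqref{eq:main},
\[
L_-L_+u=\Big(\frac{2a^2}r+a'L_-u\Big)\rd_ru,\qquad \rd_ru=\frac{L_+u-L_-u}{2a}.
\]
It follows that
\[
L_-\big(a^{-1/2}rL_+u+\Gamma(u)\big)=-\frac{a'}{2a^{3/2}}\,r\,(L_-u)^2 .
\]
For large $t$, the ingoing ray $\uC_t$ that ends at $(t,0)$ comes from the region where $u=0$. Since $|u|\ls\de$, integration along this ray gives
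\[
-a'(0)\,u(t,0)\asymp\int_{\uC_t}\xi\,(\uD u)^2\,\ud s .
\]
On the part of $\uC_t$ that lies in the support of $u$, we have $s=\ln t+O(1)$. By \eqref{eq:alg} and Lemma~\ref{lem:outgoing},
\[
\uD u=G\xi^{-2}W+O(t^{-\theta})\ \text{ for }\xi\geq\xi_\flat,\qquad \uD u=O(t^{-\theta})\ \text{ for }\xi\le\xi_\flat .
\]
Up to constant factors and an additive error $O(t^{-2\theta})$, it therefore remains to estimate $\int_{\uC_t}W^2\,\ud s$.

We parametrize $\uC_t$ by the outgoing rays that cross it. Along a bundle of outgoing rays, the width $\ud\xi$ is multiplied by $\exp\int\gamma\,\ud s$. The bundle meets $\uC_t$ in an element $\ud s=\ud\xi/(2a)$.

\pfstep{Step~2: The layer}
On the ray starting from $\rho\in J_0$, we have $W=W_\infty(\rho)+O(e^{-\theta s})$, with $W_\infty$ continuous. Put $\Lambda=-a'(0)W_\infty$. By Lemma~\ref{lem:outgoing}(1), $\Lambda(\rho)=a'(0)\phi'(\frac{\rho-1}\de)+O(\de)$.

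In $\calL_0$, the quantities $u$, $Y$ and $\xi-1$ are all $O(e^{-\theta s})$. Hence $\gamma=-1+\Lambda(\rho)+O(e^{-\theta s})$ on the ray, and $\ud s\asymp t^{-1+\Lambda(\rho)}\ud\rho$ on $\uC_t$. Up to constant factors and an error $O(t^{-2\theta})$, the layer thus contributes
\begin{equation}\label{eq:maintail}
t^{-1}\int_{J_0}\Lambda^2(\rho)\,t^{\Lambda(\rho)}\,\ud\rho=t^{-1+\Lambda_*+o(1)} .
\end{equation}
The equality holds because $\Lambda$ is continuous and $\Lambda_*>0$.

\pfstep{Step~3: The interior}
On a ray in $\calI$ that starts at time $s_0\geq0$, we have $|W|\ls e^{-\theta s_0}$ and $\gamma\le-1+C\de$. The rays that start on the initial slice contribute $O(t^{-1+C\de})$. Those that start on the axis contribute at most a constant times
\[
\int_0^{\ln t}e^{-2\theta s_0}e^{-(1-C\de)(\ln t-s_0)}\,\ud s_0\ls(t^{-2\theta}+t^{-1+C\de})\ln t .
\]
For small $\de$, we have $2\theta>1-\Lambda_*$ and $C\de<\Lambda_*$. All the error terms are therefore negligible compared with \eqref{eq:maintail}, and the corollary follows.
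\end{proof}

\end{document}
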